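\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\begin{document}
\title{On the integral Hodge conjecture for products of a curve and a Fano threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
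\maketitle

\begin{abstract}
We study whether every map from a curve to the intermediate Jacobian of a
Fano threefold comes from a family of $1$-cycles, a problem which goes back
to Voisin.

We show that the answer is negative for very general quartic threefolds,
quartic double solids, sextic double solids and double Veronese cones, and
also for members of these families defined over $\Q$. The integral Hodge
conjecture fails on the product of such a threefold with a suitable curve,
and the defect can be arbitrarily large. In particular, these threefolds
have no universal codimension two cycle.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $Y$ be a smooth complex Fano threefold and $J(Y)$ its intermediate
Jacobian. For a smooth projective variety $X$, let $Z^4(X)$ be the quotient
of the group $\Hdg^4(X)$ of integral Hodge classes of degree four by the
classes of algebraic cycles. We consider two problems on the $1$-cycles of
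$Y$:
\begin{itemize}
\item[(1)] Is $Z^4(C\times Y)=0$ for every smooth projective curve $C$?
\item[(2)] Does $Y$ have a \emph{universal codimension two cycle}, that is, a
cycle $Z\in\CH^2(J(Y)\times Y)$ such that the Abel--Jacobi invariant of
$Z_j-Z_0$ is $j$ for all $j\in J(Y)$?
\end{itemize}
The first one asks whether every morphism $C\to J(Y)$ comes from a family of
$1$-cycles. The second asks for a single family which serves for all such
morphisms. Both have a positive answer when $Y$ is stably rational, and both
can be expressed by unramified cohomology of degree three; see \cite{CTV}
for (1), and \cite{V15} and \cite{CT15} for (2).

These problems were studied by Voisin \cite{V13} for rationally connected
threefolds. She proved that (1) has a positive answer for every smooth cubic
threefold. Negative answers are known for some threefolds which are not
Fano. Following Gabber and Benoist--Ottem \cite{BO}, Colliot-Th\'el\`ene
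\cite{CT19} showed that (1) fails if $H^3(Y,\Z)$ has torsion, as it does for
the threefold of Artin and Mumford \cite{AM}. Voisin \cite{V15} showed that
(2) fails for the desingularization of a very general quartic double solid
with seven nodes. Her proof uses that $J(Y)$ is then the Jacobian of a curve,
and for the same reason (1) fails too. This does not apply to smooth quartic
double solids, where the absence of a decomposition of the diagonal might be
due to the minimal class of $J(Y)$ alone. For recent work on minimal classes
see \cite{EGFS}, and for the analogue of (2) for zero-cycles see \cite{Al}.

We treat the smooth members of the following families of hypersurfaces:
\begin{itemize}
\item[(i)] quartics in $\PP^4$;
\item[(ii)] quartics in $\PP(1,1,1,1,2)$, the quartic double solids;
\item[(iii)] sextics in $\PP(1,1,1,1,3)$, the sextic double solids;
\item[(iv)] sextics in $\PP(1,1,1,2,3)$, the double Veronese cones.
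\end{itemize}
Together with $\PP^3$, the quadric and the cubics, for which (1) holds, these
are all the smooth Fano threefolds that are weighted hypersurfaces. For a
prime $\ell$, we consider the following condition on a smooth projective
threefold $Y$:
\begin{quote}
$(\ast)_\ell$\quad for every $N\geq1$, there are a smooth connected projective
curve $C$ and a surjection $Z^4(C\times Y)\to(\Z/\ell)^N$.
\end{quote}
Our main result is:

\begin{thm}\label{thm:fano}
In each of the families {\rm(i)--(iv)}, the following hold.

{\rm(1)} A very general member satisfies $(\ast)_2$.

{\rm(2)} The smooth members which are defined over $\Q$ and satisfy
$(\ast)_2$ are Zariski dense.
\end{thm}

\begin{cor}\label{cor:universal}
Let $Y$ be as in Theorem \ref{thm:fano} {\rm(1)} or {\rm(2)}.

{\rm(1)} No cycle in $\CH^2(J(Y)\times Y)$ induces multiplication by an odd
integer on $J(Y)$. In particular, $Y$ has no universal codimension two cycle.

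{\rm(2)} The groups $H^3_{\mathrm{nr}}(F(Y)/F,\Q/\Z)$ have unbounded order as
$F$ runs through the function fields of complex curves.
\end{cor}

To our knowledge, both problems were open for each of the four families, and
no smooth Fano threefold was known for which (1) fails. Note that the
integral cohomology of the fourfolds $C\times Y$ is torsion free. Corollary
\ref{cor:universal} (2) contrasts with the case of smooth Fano hypersurfaces
of dimension at least five, whose third unramified cohomology is constant
over every extension field \cite{CT15}.

Theorem \ref{thm:fano} is deduced from a criterion which involves only an
open subset of a degenerate fiber.

\begin{thm}\label{thm:criterion}
Let $B\subset\A^1_\C$ be an open neighborhood of $0$, and let $\cY\to B$ be a
flat projective morphism. Assume:
\begin{itemize}
\item[{\rm(a)}] for $t\neq0$, the fiber $Y_t$ is a smooth connected
threefold, $H^{3,0}(Y_t)=0$, and $H^3(Y_t,\Z)$ is torsion free;
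\item[{\rm(b)}] the fiber $Y_0$ has an open subscheme $U$ isomorphic to
$X\setminus D$, where $X$ is a smooth connected projective threefold and
$D\subset X$ is closed;
\item[{\rm(c)}] there is a class $\beta\in H^3(X,\Z)$ of $\ell$-power order
with $\beta|_D=0$ and $\beta|_U\neq0$.
\end{itemize}
Then there is a finitely generated subring $A\subset\C$ such that $Y_t$
satisfies $(\ast)_\ell$ for every $t\in B\setminus\{0\}$ whose inverse is not
integral over $A$.
\end{thm}

The class $\beta$ produces a cyclic \'etale cover of $J(Y_t)$. Its pull-back
along any family of $1$-cycles is unramified at certain valuations. On the
other hand, $J(Y_t)$ degenerates to a semi-abelian variety, and the cover
specializes to a nontrivial Kummer cover of a subgroup $\G_m$.

Degeneration to the Artin--Mumford threefold was introduced by Voisin
\cite{V15} to disprove stable rationality in the family (ii). The other three
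families were shown to be stably irrational in \cite{CTP}, \cite{Be2} and
\cite{HT}. The idea of imposing vanishing on the boundary, in place of a
condition on the singularities of $Y_0$, is due to Schreieder \cite{Sch}.
Testing a correspondence against a Kummer cover of $\G_m$ is the method of
\cite{BO} and \cite{CT19}, where an elliptic curve degenerates and the other
factor is fixed. Here the threefold itself degenerates, and the local
invariant cycle theorem shows that the torsion of the special fiber is seen
by the toric part of the limit of $J(Y_t)$.

In \S\ref{sec:residues}, we prove two lemmas on correspondences and
residues. In \S\ref{sec:AM}, we describe an affine part of the
Artin--Mumford threefold. Theorem \ref{thm:criterion} is proved in
\S\ref{sec:degeneration}. Finally, in \S\ref{sec:fano}, we deduce Theorem
\ref{thm:fano} and Corollary \ref{cor:universal}.

\begin{notation}
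Homology and cohomology with coefficients in $\Z$ or $\Q$ are singular.
Cohomology with finite coefficients is \'etale cohomology, which we identify
with singular cohomology for complex varieties. We identify $\mu_n$ with
$\Z/n$ by means of $e^{2\pi i/n}$ and omit Tate twists.

Let $L\supset\C$ be a field. The Kummer class of $g\in L^\ast$ is written
$(g)\in H^1(L,\Z/n)$. A valuation $v$ of $L$ with value group $\Lambda$, of
any rank, has the residue map
\[
 \partial_v\colon H^1(L,\Z/n)\to\Lambda/n\Lambda;\quad (g)\mapsto v(g).
\]
We also apply $\partial_v$ to classes on a variety with function field $L$.
\end{notation}

\section{Preliminaries of correspondences and residues}\label{sec:residues}

Let $Y$ be a smooth connected projective threefold such that $H^{3,0}(Y)=0$
and $H^3(Y,\Z)$ is torsion free. Then $J(Y)$ is an abelian variety and
\[
 H_1(J(Y),\Z)=H^3(Y,\Z)=H_3(Y,\Z).
\]
Hence a class $u\in H^3(Y,\Z/n)$ defines, by evaluation on $3$-cycles, a class
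\[
 u^\sharp\in\Hom(H_3(Y,\Z),\Z/n)=H^1(J(Y),\Z/n).
\]

Let $C$ be a smooth connected projective curve. For
$\alpha\in H^4(C\times Y,\Z)$, put
\[
 \alpha^\ast u=p_{C\ast}(\alpha\cup p_Y^\ast u)\in H^1(C,\Z/n).
\]
A morphism $\phi\colon C\to J(Y)$ induces a morphism of Hodge structures on
$H_1$, and so gives a Hodge class
$\alpha_\phi\in H^1(C,\Z)\otimes H^3(Y,\Z)$. We fix its sign so that
\begin{equation}\label{eq:alpha}
 \alpha_\phi^\ast u=\phi^\ast u^\sharp .
\end{equation}

In the rest of this section, $\cO\subsetneq\C$ is a valuation ring of $\C$ in
which $n$ is invertible. We write $\fm$ for its maximal ideal and $\kappa$
for its residue field. Since $\C$ is algebraically closed, $\cO$ is
henselian, $\kappa$ is algebraically closed, and the value group is
divisible.

First, we give a necessary condition for $\alpha$ to be algebraic. Compare
\cite{BO} and \cite{CT19}.

\begin{lem}\label{lem:unramified}
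Let $\cX$ be a projective $\cO$-scheme of finite presentation with generic
fiber $Y$, and assume that $u\in H^3(Y,\Z/n)$ extends to $\cX$. Let $v$ be a
valuation of $\C(C)$ whose ring $\cO_v$ contains $\cO$. If
$\alpha\in H^4(C\times Y,\Z)$ is algebraic, then
$\partial_v(\alpha^\ast u)=0$.
\end{lem}

\begin{proof}
We may assume that $\alpha$ is the class of an integral surface
$Z\subset C\times Y$. If $Z$ lies in a fiber over $C$, then $\alpha^\ast u$
vanishes at the generic point of $C$. So assume that $Z$ dominates $C$, and
hence is flat over $C$.

Let $q\colon\mathcal Z\to S$ be proper, flat and of finite presentation, with
fibers of dimension one and with $n$ invertible on $S$. There is a trace map
$Rq_\ast\mu_n\to\Z/n[-2]$ which commutes with arbitrary base change
(\cite{SGA4}, XVIII, Th\'eor\`eme 2.9). In our situation it induces
\[
 \mathrm{Tr}_q\colon H^3(\mathcal Z,\Z/n)\to H^1(S,\Z/n).
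\]
For $Z\to C$, the trace of the pull-back of $u$ is $\alpha^\ast u$, by the
compatibility of traces and cycle classes (\cite{SGA4h}, Cycle, \S2.3).

The generic fiber of $Z\to C$ is a $\C(C)$-point of the Hilbert scheme of
$\cX$ over $\cO$. By the valuative criterion, it extends to a closed
subscheme $\mathcal Z\subset\cX\otimes_{\cO}\cO_v$ which is flat and of
finite presentation over $\cO_v$. We pull back an extension of $u$ to
$\mathcal Z$ and take its trace. This is an element of
\[
 H^1(\cO_v,\Z/n)=\cO_v^\ast/(\cO_v^\ast)^n
\]
which agrees with $\alpha^\ast u$ over $\C(C)$. Thus $\alpha^\ast u$ is the
Kummer class of a unit of $\cO_v$.
\end{proof}

Secondly, we construct curves on which a given Kummer class has prescribed
residues.

\begin{lem}\label{lem:curve}
Let $\cV$ be a smooth affine $\cO$-scheme with irreducible generic fiber
$\cV_\C$, and let $g$ be a unit on $\cV$. Let $\Gamma\subset\cV_\kappa$ be a
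closed curve, identified with an open neighborhood of $1$ in
$\Spec\kappa[x^{\pm1}]$. Assume that
\[
 g|_\Gamma=x^ch^n
\]
for an integer $c$ and a unit $h$ on $\Gamma$. Then for every $N\geq1$, there
are a smooth connected affine complex curve $C^\circ$, morphisms
$\phi_1,\dots,\phi_N\colon C^\circ\to\cV_\C$, and valuations $v_1,\dots,v_N$
of $\C(C^\circ)$ with the following properties. The ring of $v_i$ contains
$\cO$, the target of $\partial_{v_i}$ is $\Z/n$, and
\[
 \partial_{v_i}(g\circ\phi_j)=c\,\delta_{ij}.
\]
\end{lem}

\begin{proof}
Let $\Spec R$ be the $N$-fold product of $\cV$ over $\cO$, and let $r+1$ be
its relative dimension. Let $\eta_i$ be the generic point of the curve
\[
 \{1\}\times\dots\times\Gamma\times\dots\times\{1\}\subset\Spec(R\otimes\kappa),
\]
with $\Gamma$ in the $i$-th place. The local ring of $R\otimes\kappa$ at
$\eta_i$ is regular of dimension $r$. By the Chinese remainder theorem, there
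are $f_1,\dots,f_r\in R$ whose images generate its maximal ideal for every
$i$.

Embed $\Spec R$ in an affine space over $\cO$ so that the $f_k$ are among the
coordinates. We may add to each $f_k$ a polynomial of degree at most one with
coefficients in $\fm$, since this does not change its reduction. As $\fm$ is
infinite, the resulting $r$-tuples are Zariski dense among all $r$-tuples of
affine linear forms over $\C$. By Bertini's theorem, we may therefore assume
that the generic fiber $C^\circ$ of
\[
 \mathcal C=\Spec R/(f_1,\dots,f_r)
\]
is a smooth connected curve. Let $\phi_j$ be its $j$-th projection to
$\cV_\C$.

By the Jacobian criterion, $\mathcal C$ is smooth over $\cO$ at $\eta_i$, of
relative dimension one. Its local ring at $\eta_i$ is thus a localization of
an \'etale algebra over the Gauss valuation ring in one variable over $\cO$.
Hence it is a valuation ring with the same value group as $\cO$
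(\cite{Stacks}, Tag 0ASJ). Its fraction field is $\C(C^\circ)$ and its
residue field is $\kappa(x)$.

Let $v_i$ be the composite of this valuation with the order at $x=0$ on
$\kappa(x)$. Its ring contains $\cO$. Its value group $\Lambda_i$ contains
$\Z$ with uniquely divisible quotient, so $\Lambda_i/n\Lambda_i=\Z/n$. The
function $g\circ\phi_j$ is a unit at $\eta_i$. Its reduction is $x^ch^n$ if
$j=i$, and a nonzero constant otherwise. This gives the stated residues.
\end{proof}

\section{Preliminaries of Artin--Mumford threefolds}\label{sec:AM}

Let $M$ be a symmetric $4\times4$ matrix of linear forms in
$x_0,x_1,x_2,z$, and put $f=\det M$. We use the following result.

\begin{prop}[\cite{AM}; see also \cite{Be1}, \S6]\label{prop:AM}
For general $M$, the singular locus of the quartic surface $f=0$ consists of
ten ordinary double points, at which $M$ has rank two. Let $X$ be the blow-up
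of the double solid $y^2=f$ at its ten nodes. Then $X$ is smooth and
$H^3(X,\Z)$ contains an element $\beta$ of order two.
\end{prop}

We choose the coordinates so that $P=(0:0:0:1)$ is one of the nodes and
$x_0=0$ is a general plane through $P$. By Bertini's theorem, the plane
quartic $f=x_0=0$ has an ordinary double point at $P$ and no other singular
point. We can write
\begin{equation}\label{eq:f}
 f=f_2z^2+f_3z+f_4,
\end{equation}
where $f_i$ is a form of degree $i$ in $x_0,x_1,x_2$.

We may and do assume that $f$ has rational coefficients. Indeed, the matrices
$M=x_0M_0+x_1M_1+x_2M_2+zM_3$ with $M_3$ of rank two form an irreducible
variety in which the $\Q$-points are dense, and our conditions hold on a
non-empty open subset of it.

Let $D\subset X$ be the union of the ten exceptional quadrics and the strict
transform $S$ of the surface $x_0=0$. Then $U=X\setminus D$ is the smooth
locus of the affine hypersurface
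\begin{equation}\label{eq:affine}
 y^2=f(1,x_1,x_2,z)
\end{equation}
in $\A^4$.

\begin{lem}\label{lem:boundary}
We have $\beta|_D=0$ and $\beta|_U\neq0$.
\end{lem}

\begin{proof}
The surface $S$ is the minimal resolution of a double plane branched along a
quartic with one node. Projection from $P$ makes it birational to a conic
bundle over $\PP^1$, so it is rational. It meets the exceptional quadric $Q$
over $P$ in a smooth conic $E$, and it is disjoint from the other nine
quadrics. None of these surfaces has integral homology or cohomology in odd
degree. The Mayer--Vietoris sequences therefore give
\begin{align*}
 H^3(D,\Z)&=\operatorname{Coker}\bigl(H^2(S,\Z)\oplus H^2(Q,\Z)\to H^2(E,\Z)\bigr),\\
 H_3(D,\Z)&=\operatorname{Ker}\bigl(H_2(E,\Z)\to H_2(S,\Z)\oplus H_2(Q,\Z)\bigr).
\end{align*}
Both groups vanish, because a line on $Q$ has intersection number one with
$E$. The first vanishing gives $\beta|_D=0$. By Poincar\'e duality on $X$,
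there is an exact sequence
\[
 H_3(D,\Z)\to H^3(X,\Z)\to H^3(U,\Z),
\]
so the second gives $\beta|_U\neq0$.
\end{proof}

\section{The case of a degeneration with torsion}\label{sec:degeneration}

In this section we prove Theorem \ref{thm:criterion}. We need three standard
results.

\begin{itemize}
\item[(A)] \emph{The local invariant cycle theorem} (\cite{BBD}, Corollaire
6.2.9). Consider a flat projective morphism from a smooth complex variety to
a smooth curve. Let $Y_0$ be a fiber, $Y_s$ a nearby smooth fiber and $T$ the
local monodromy. Then the image of $H^i(Y_0,\Q)\to H^i(Y_s,\Q)$ is the space
of $T$-invariants. Dually, the kernel of $H_i(Y_s,\Q)\to H_i(Y_0,\Q)$ is the
image of $T-1$.
\item[(B)] (\cite{De}, 4.4.3.) On a smooth complex variety, a polarizable
variation of torsion free $\Z$-Hodge structures of type $\{(-1,0),(0,-1)\}$
is the first homology of an abelian scheme.
\item[(C)] (\cite{SGA7}, IX, Th\'eor\`eme 2.4 and Proposition 3.5.) Let $J$
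be an abelian scheme over the complement of a point $o$ in a smooth complex
curve. Assume that the local monodromy $T$ on the first homology $H$ of a
nearby fiber is unipotent, and put
\[
 W=H\cap(T-1)H_\Q .
\]
Then the identity component $G$ of the N\'eron model has semi-abelian fiber
$G_o$. The $n$-torsion points of $G_o$ lift uniquely to $n$-torsion sections
over the henselization at $o$. This identifies the $n$-torsion of the maximal
torus of $G_o$ with $W/nW\subset H/nH$.
\end{itemize}

\begin{proof}[Proof of Theorem {\rm\ref{thm:criterion}}]
There are four steps. In Step 1, we find a class $u$ with finite coefficients
which extends over the special fiber but does not vanish on $W$. In Step 2,
we compute the cover attached to $u$ on the toric part of the degenerate
intermediate Jacobian. In Step 3, we transport these data to a valuation ring
of $\C$. In Step 4, we compare the residues of Lemmas \ref{lem:unramified}
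and \ref{lem:curve}.

\medskip
{\bf Step 1.} Make a base change $t=s^e$ so that the local monodromy $T$ at
$s=0$ becomes unipotent. The family is smooth along $U$, since it is flat and
$U$ is smooth. Let $\cY'$ be a projective resolution of the new total space
which is an isomorphism over its regular locus. The fibers $Y'_s=Y_{s^e}$ for
$s\neq0$ are unchanged, and we still have an open immersion
$\iota\colon U\to Y'_0$. For small $s\neq0$, put $H=H_3(Y'_s,\Z)$ and
$W=H\cap(T-1)H_\Q$, and let
\[
 \spe\colon H\to H_3(Y'_0,\Z)
\]
be the specialization map.

Since $\beta|_D=0$, the class $\beta$ lifts to an element
\[
 a\in H^3_c(U,\Z)=H_3(U,\Z).
\]
The family is a submersion along $U$. We can therefore move a compact cycle
representing $a$ into a nearby fiber. This gives $w\in H$ with
$\spe(w)=\iota_\ast a$.

We claim that $w\in W$. The image of $a$ in $H_3(X,\Z)$ is Poincar\'e dual to
$\beta$, hence torsion. So $a$ pairs trivially with the image of
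$H^3(X,\Q)\to H^3(U,\Q)$. This image is the same for all smooth
compactifications of $U$ (\cite{De}, Corollaire 3.2.17). Taking a
compactification to which $\iota$ extends, we see that $\iota_\ast a$ pairs
trivially with $H^3(Y'_0,\Q)$. Thus $\spe(w)$ is torsion, and the claim
follows from (A).

Since $U$ is open in the compact space $Y'_0$, we have a restriction map to
Borel--Moore homology
\[
 H_3(Y'_0,\Z)\to H_3^{\mathrm{BM}}(U,\Z)=H^3(U,\Z).
\]
It sends $\iota_\ast a$ to $\beta|_U$. This is a nonzero element of
$\ell$-power order in a finitely generated group. Hence, for some power $n$
of $\ell$, there is a homomorphism $H_3(Y'_0,\Z)\to\Z/n$ which does not kill
$\spe(w)$. By the universal coefficient theorem it comes from a class in
$H^3(Y'_0,\Z/n)$. By proper base change, this class extends over an \'etale
neighborhood $(B',o)$ of $s=0$. We take $B'$ affine and connected, with $o$
the only zero of $s$, and we keep the name $\cY'$ for the family over $B'$.
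We have obtained a class
\[
 u\in H^3(\cY',\Z/n)
\]
whose evaluation $H\to\Z/n$ is nonzero on $W$.

\medskip
{\bf Step 2.} By the assumption (a) and by (B), the intermediate Jacobians of
the fibers form an abelian scheme $J$ over $B'\setminus\{o\}$. Evaluation of
$u$ on the fibers is a homomorphism $J[n]\to\Z/n$, which we also denote by
$u$. Push out the $J[n]$-torsor $[n]\colon J\to J$ along $u$. We get a
$\Z/n$-torsor $\mathcal P$ over $J$. Its class on the fiber $J(Y'_b)$ is
$u_b^\sharp$, where $u_b$ is the restriction of $u$ to $Y'_b$.

Let $G\to B'$ be the identity component of the N\'eron model of $J$. Then $G$
is smooth and $G_o$ is a smooth connected divisor. In the Gysin sequence
\[
 H^1(G,\Z/n)\to H^1(J,\Z/n)\to H^0(G_o,\Z/n)=\Z/n,
\]
the second map can be computed on the zero section, which is transversal to
$G_o$. The torsor $\mathcal P$ is trivial on this section. Hence it extends
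to $G$, and we use the same letter for the extension.

By (C), the $n$-torsion of the maximal torus of $G_o$ is $W/nW$, on which $u$
is nonzero. Write this torus as a product of copies of $\G_m$. Then $u$ is
nonzero on the $n$-torsion of one factor
\[
 \G_m=\Spec\C[x^{\pm1}]\subset G_o .
\]

We compute $\mathcal P$ on this factor. By construction, $[n]^\ast\mathcal P$
has a section over $J$ which is changed by $u(\sigma)$ under translation by
an $n$-torsion section $\sigma$. Since $G$ is normal, this section extends to
$G$. Over the henselization at $o$, the same rule holds for every $n$-torsion
section of $G$, because it holds on the dense open subset $J$. Restricting to
$\G_m$, we find that $\mathcal P|_{\G_m}$ is the push-out of
$[n]\colon\G_m\to\G_m$ along the nonzero map $u\colon\mu_n\to\Z/n$. Its class
is therefore $(x^c)$ for an integer
\begin{equation}\label{eq:c}
 c\not\equiv0\pmod n .
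\end{equation}

Choose an affine open neighborhood $V\subset G$ of the identity of $G_o$ on
which the class of $\mathcal P$ is the Kummer class of a unit $g$. Put
$\Gamma=V\cap\G_m$. Then
\begin{equation}\label{eq:g}
 g|_\Gamma=x^ch^n
\end{equation}
for a unit $h$ on $\Gamma$, and
\begin{equation}\label{eq:fiber}
 u_b^\sharp|_{V_b}=(g|_{V_b})\quad\text{for all }b\in B'(\C)\setminus\{o\}.
\end{equation}

\medskip
{\bf Step 3.} Choose a finitely generated subring $A\subset\C$, containing
$1/n$ and $e^{2\pi i/n}$, over which the following data are defined, together
with their stated properties:
\begin{itemize}
\item the curve $B'$, the \'etale map $s\colon B'\to\A^1$ and the point $o$
over $s=0$;
\item the projective morphism $\cY'\to B'$ and the class $u$;
\item the smooth affine morphism $V\to B'$ and the unit $g$;
\item the closed immersion $\Gamma\to V_o$, the identification of $\Gamma$
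with an open neighborhood of the unit section of $\G_m$, and the equation
\eqref{eq:g}.
\end{itemize}
For the class $u$, this is possible because \'etale cohomology commutes with
filtered limits of quasi-compact separated schemes with affine transition
maps.

Let $t\in B\setminus\{0\}$ be such that $1/t$ is not integral over $A$. Then
there is a valuation ring $\cO$ of $\C$ which contains $A$ but not $1/t$.
Thus $t$ lies in its maximal ideal $\fm$, and so does an $e$-th root $s_0$ of
$t$. Since $\cO$ is henselian and $s$ is \'etale, there is an $\cO$-point $b$
of the model of $B'$ which satisfies $s(b)=s_0$ and is congruent to $o$
modulo $\fm$.

Pull back the above data along $b$, and put $Y=Y_t$. We obtain a projective
$\cO$-scheme $\cX$ of finite presentation with generic fiber $Y$, to which
$u_b\in H^3(Y,\Z/n)$ extends. We also obtain a smooth affine $\cO$-scheme
$\cV$ with a unit $g$. Its special fiber contains the curve $\Gamma_\kappa$,
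on which \eqref{eq:g} holds. Its generic fiber $V_b$ is open in $J(Y)$, and
it is non-empty by flatness. Hence the hypotheses of Lemmas
\ref{lem:unramified} and \ref{lem:curve} are satisfied.

\medskip
{\bf Step 4.} Fix $N\geq1$. Take $C^\circ$, $\phi_j$ and $v_i$ as in Lemma
\ref{lem:curve}, and let $C$ be the smooth completion of $C^\circ$. Each
$\phi_j$ extends to a morphism $C\to J(Y)$. Define
\[
 \rho\colon\Hdg^4(C\times Y)\to(\Z/n)^N;\quad
 \alpha\mapsto\bigl(\partial_{v_i}(\alpha^\ast u_b)\bigr)_{1\leq i\leq N}.
\]
By Lemma \ref{lem:unramified}, this homomorphism factors through
$Z^4(C\times Y)$. By \eqref{eq:alpha}, \eqref{eq:fiber} and Lemma
\ref{lem:curve}, we have
\[
 \partial_{v_i}(\alpha_{\phi_j}^\ast u_b)
 =\partial_{v_i}(\phi_j^\ast u_b^\sharp)
 =\partial_{v_i}(g\circ\phi_j)=c\,\delta_{ij}.
\]
In view of \eqref{eq:c}, the image of $\rho$ is a finite abelian $\ell$-group
containing a subgroup $(\Z/\ell)^N$. It therefore has $(\Z/\ell)^N$ as a
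quotient, and $Y$ satisfies $(\ast)_\ell$.
\end{proof}

\section{The case of Fano hypersurfaces}\label{sec:fano}

We now apply Theorem \ref{thm:criterion} to pencils through a singular
hypersurface containing the open set $U$ of \S\ref{sec:AM}.

\begin{proof}[Proof of Theorem {\rm\ref{thm:fano}}]
Let $f$ be as in \eqref{eq:f}. For each family, we define a weighted
homogeneous polynomial $F_0$ with rational coefficients:
\[
\begin{array}{c|c|l}
 \text{family}&\text{weights of }(x_0,x_1,x_2,z,y)&F_0\\ \hline
 \text{(i)}&(1,1,1,1,1)&x_0^2y^2-f\\
 \text{(ii)}&(1,1,1,1,2)&y^2-f\\
 \text{(iii)}&(1,1,1,1,3)&y^2-x_0^2f\\
 \text{(iv)}&(1,1,1,2,3)&y^2-f_2z^2-x_0f_3z-x_0^2f_4
\end{array}
\]
In every case, the part $x_0\neq0$ of the hypersurface $F_0=0$ is the affine
hypersurface \eqref{eq:affine}.

Let $F_1$ be a polynomial of the same degree. We require that its affine cone
be smooth outside the origin, and that the hypersurface $F_1=0$ avoid the
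singular points of the ambient space. These conditions define a non-empty
open set of polynomials. Consider the pencil
\[
 \cY\colon\ F_0+tF_1=0 .
\]
It is flat over $\A^1$, as none of its equations is identically zero. Let $B$
be obtained from $\A^1$ by removing the finitely many $t\neq0$ for which
$F_0+tF_1$ violates the above conditions.

We check (a). For $t\in B\setminus\{0\}$, the fiber $Y_t$ is a smooth Fano
threefold, so $H^{3,0}(Y_t)=0$. The link of its affine cone is $2$-connected
(\cite{Mi}, Theorem 5.2) and is a circle bundle over $Y_t$. Hence $Y_t$ is
simply connected with $H_2(Y_t,\Z)=\Z$, and its integral cohomology is
torsion free. The conditions (b) and (c) hold with $\ell=2$ by Lemma
\ref{lem:boundary}.

Let $A$ be given by Theorem \ref{thm:criterion}. Since $A$ is finitely
generated and of characteristic zero, only finitely many primes $p$ are
invertible in $A$. For any other prime, $1/p$ is not integral over $A$. We
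conclude:
\begin{equation}\label{eq:primes}
 \text{the threefold $F_0+pF_1=0$ satisfies $(\ast)_2$ for all but finitely many primes $p$.}
\end{equation}

We first prove (2). Take $F_1$ with rational coefficients. By
\eqref{eq:primes}, the Zariski closure of the set in question contains the
whole pencil, and in particular the hypersurface $F_1=0$. Since such
hypersurfaces are Zariski dense, (2) follows.

Next we prove (1). Take $F_1$ with coefficients algebraically independent
over $\Q$. The coefficients of $F_0+pF_1$ are then algebraically independent
too, and any two polynomials with this property are conjugate under an
automorphism of $\C$. By \eqref{eq:primes}, it remains to see that $(\ast)_2$
is invariant under such conjugation. A Fano threefold $Y$ is rationally
connected, so $\CH_0(C\times Y)$ is supported on a curve. For smooth
projective varieties with $\CH_0$ supported on a surface, the theorem of
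Colliot-Th\'el\`ene and Voisin (\cite{CTV}, Th\'eor\`eme 1.1) identifies
$Z^4$ with the third unramified cohomology group. Thus
\begin{equation}\label{eq:CTV}
 Z^4(C\times Y)\cong H^3_{\mathrm{nr}}(\C(C\times Y)/\C,\Q/\Z).
\end{equation}
The right-hand side does not change when $C$ and $Y$ are conjugated by an
automorphism of $\C$. Hence every member with algebraically independent
coefficients satisfies $(\ast)_2$, which proves (1).
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:universal}}]
(1) By the K\"unneth formula,
\[
 \Hdg^4(C\times Y)\cong H^4(Y,\Z)\oplus\Hom(J(C),J(Y))\oplus H^2(Y,\Z).
\]
The first summand is algebraic because the integral Hodge conjecture holds
for uniruled threefolds \cite{V06}, and the last one is algebraic by the
Lefschetz theorem on $(1,1)$-classes. Every element of the middle summand has
the form $\alpha_\phi$ for a morphism $\phi\colon C\to J(Y)$.

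Suppose that $Z\in\CH^2(J(Y)\times Y)$ induces multiplication by $k$ on
$J(Y)$. Then the middle component of the class of
$(\phi\times\mathrm{id})^\ast Z$ is $\pm k\alpha_\phi$. Hence $k$ annihilates
$Z^4(C\times Y)$ for every curve $C$, and $(\ast)_2$ forces $k$ to be even.

(2) Put $F=\C(C)$. A discrete valuation of $F(Y)$ which is trivial on $F$ is
also trivial on $\C$. Therefore $H^3_{\mathrm{nr}}(F(Y)/F,\Q/\Z)$ contains
the group \eqref{eq:CTV}, whose order is unbounded by $(\ast)_2$.
\end{proof}

\end{document}
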